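\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{re}[teo]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}

\title{\bf Absence of subdiffusion for the random walk on the exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We study a random walk on $\Z$ whose bias, at each step, depends on
  whether its site is occupied in a stationary symmetric exclusion
  process. The walk is known to have Gaussian fluctuations except
  possibly at one critical density. There, subdiffusive, diffusive and
  superdiffusive behaviors have all been proposed. We rule out the
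  first of these at the level of exponents: for every choice of the
  parameters, almost surely the walk reaches distance $n^{1/2-o(1)}$
  within time $n$. When particles and holes play symmetric roles, the
  position at time $n$ has at least this size with probability bounded
  away from zero, so that its variance is at least $n^{1-o(1)}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The motion of a tracer in a one dimensional random medium depends
dramatically on how fast the medium evolves. In a frozen medium without
an average bias the tracer is trapped, and in time $n$ it covers only a
distance of order $\log^2 n$ \cite{Si}. In a medium that is quickly
renewed it behaves as an ordinary random walk. Media with a conserved
density lie between these two cases. A density fluctuation of width
$L$ lasts for a time of order $L^2$, which is also the time that a
diffusing tracer needs to leave it, so that it is not clear whether
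traps matter. The standard model of this situation is a random walk
that has one bias on the occupied sites of a symmetric exclusion
process and another one on the empty sites.

This model is by now well understood when the walk outruns the
particles. By \cite{HKT,CKR} there is a critical density $\rho_c$ such
that, at every other density, the walk has a nonzero speed and
satisfies a functional central limit theorem. The size of the
fluctuations at $\rho_c$ is instead controversial. The simulations in
\cite{AT}, performed for a continuous time walk, led to conjecture both
subdiffusive and superdiffusive regimes, according to the parameters.
For closely related models, a displacement of order $n^{2/3}$ is
obtained by a self-consistent approximation in \cite{Go}, while
\cite{Hu} predicts the order $n^{1/2}$ up to logarithmic corrections.
The problem is posed in \cite{HKT} and again in \cite{CKR}, where it is
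pointed out that rigorous bounds are missing in both directions.

Our aim is to decide whether the walk can be subdiffusive. We show that
no exponent smaller than $1/2$ can occur, however slow the exclusion
process and however strong the two biases. More precisely, almost
surely the walk reaches within time $n$ a distance at least
$\sqrt n\exp\{-C\sqrt{\log n}\,\log\log n\}$. In the presence of the
particle-hole symmetry, the same bound holds for the position at time
$n$ with probability bounded away from zero. The exponent $1/2$ is the
one predicted in \cite{Hu}. We prove no upper bound, and the choice
between diffusion and superdiffusion remains open.

The proof rests on the following mechanism. The displacements, over
consecutive time intervals, of walks that all start from the origin are
positively correlated. Their sum is therefore at least as spread out as
a sum of independent variables. The increments of the true walk need
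not have this property, because each of them starts from a point
selected by the environment, and this is how traps act. Suppose however
that the walk is much slower than the particles. We can then translate
the whole environment along with the walk, and hide these translations
by adding particles with a density too small to be detected. A walk
that is very slow at one scale thus grows almost diffusively at the
next ones.

Two difficulties have to be overcome. Hiding a translation takes time,
and the displacement during that time has to be negligible. Moreover,
the comparison with independent variables holds only in expectation, so
that rare large displacements have to be controlled. Both are handled
by a tail estimate: a large displacement is unlikely to be undone, and
it must therefore be rare if the walk is still close to the origin at a
much later time.

The random walk on the exclusion process goes back to \cite{AHR}, and
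limit theorems in ballistic regimes were first obtained in
\cite{ASV,HS}. A walk that is slowed down with the scaling parameter is
studied in \cite{JM}, and a medium evolving by the deterministic heat
equation in \cite{HS2}. The result closest to ours is in \cite{BHKT},
where a lower bound $n^\xi$, for some $\xi>0$, is proven for symmetric
walks. It requires a weak coupling and a fast polynomial decoupling of
the environment, which the exclusion process does not satisfy. As in
\cite{BHKT}, we glue trajectories by positive association. We also use
the coalescing flow of \cite{BHT,HKT}, the lateral decoupling of
\cite{HKT}, and a variant of the couplings with sprinkling developed in
\cite{BT,CKR}.

\section{The model and its basic properties}
\label{sec:mod}

Fix $\nu>0$, $\rho\in(0,1)$, and $p_0,p_1\in[0,1]$. Let
$\eta=(\eta_t)_{t\ge0}$ be the symmetric exclusion process on $\Z$
started from the Bernoulli product measure with density $\rho$, which
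is reversible. Unless otherwise stated we realize $\eta$ by
\emph{stirring}: each bond has a Poisson clock of rate $\nu$, and when
it rings the contents of its endpoints are exchanged. The content of
each site thus follows a \emph{stirring trajectory}, which is a random
walk jumping at rate $\nu$ in each direction.

Let $U(t,x)$, $t\in\Z_+$, $x\in\Z$, be independent uniform variables on
$[0,1]$, independent of $\eta$. The \emph{arrow} at $(t,x)$ is $+1$ if
$U(t,x)\le p_{\eta_t(x)}$ and $-1$ otherwise. For integers $s\le t$, we
denote by $\Phi_{s,t}(x)$ the position at time $t$ of the path that
starts from $x$ at time $s$ and follows the arrows. The random walk and
its maximal displacement are
\begin{equation*}
  X_t:=\Phi_{0,t}(0),\qquad
  X^*_T:=\max\{|X_t|:\ t\in\Z_+,\ t\le T\}.
\end{equation*}
The joint law of $(\eta,U)$ is denoted by $\PP$. It is invariant under
translations of space and time. Our main result is the following; its
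proof is completed in Section~\ref{sec:low}.

\begin{teo}
  \label{t:main}
  Set $a_n:=\sqrt n\,\exp\{-108\sqrt{\log n}\,\log\log n\}$.
  \begin{itemize}
  \item[(i)] For every choice of $\nu,\rho,p_0,p_1$, almost surely
    $X_n^*\ge a_n$ for all $n$ large enough.
  \item[(ii)] If $\rho=1/2$ and $p_0+p_1=1$, then
    $\PP(|X_n|\ge a_n)\ge 1/22$ for all $n$ large enough. In
    particular, $\mathrm{Var}(X_n)\ge n^{1-o(1)}$.
  \end{itemize}
\end{teo}

\begin{re}
  If $p_0,p_1\in(0,1)$ are distinct, the density in (ii) is the
  critical one \cite{CKR}, and for $\nu=0$ the model in (ii) is Sinai's
  walk. The theorem then shows that an arbitrarily slow stirring raises
  the displacement from $\log^2n$ to at least $n^{1/2-o(1)}$.
\end{re}

By reflecting space if necessary, we assume $p_1\ge p_0$, so that the
arrows are increasing functions of $\eta$. Reflecting space and
exchanging particles with holes preserves this assumption, maps
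$(\rho,p_0,p_1)$ to $(1-\rho,1-p_1,1-p_0)$, and changes $X$ into $-X$.
When we argue \emph{by symmetry} we refer to this transformation.

We always start paths at even times from even sites. Two such paths
cannot cross without coalescing. Hence $\Phi_{s,t}(x)$ is nondecreasing
in the even variable $x$ and in each arrow. An event is
\emph{increasing} if its indicator is a nondecreasing function of the
arrows.

\begin{lemma}
  \label{l:fkg}
  Let $t\in\Z_+$ and let $A,B$ be increasing events that depend on the
  arrows at times in $[0,t)$ and in $[t,\infty)$, respectively. Then
  $\PP(A\cap B)\ge\PP(A)\PP(B)$.
\end{lemma}

\begin{proof}
  The two events are independent given $\eta_t$. By the stirring
  construction $\PP(B|\eta_t)$ is a nondecreasing function of $\eta_t$,
  and by reversibility so is $\PP(A|\eta_t)$. Since $\eta_t$ has a
  product law, Harris' inequality applies.
\end{proof}

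From now on we fix a large time horizon $n$ and set
\begin{equation}
  \label{eq:par}
  \lambda:=\log n,\qquad \Lambda:=\lambda^{21},\qquad
  K:=\lceil e^{\sqrt\lambda}\rceil,\qquad
  G:=\lambda^{4\sqrt\lambda},
\end{equation}
so that $a_n=\sqrt n\,G^{-27}$. Each fixed power of $\lambda$ is $o(K)$
and each fixed power of $K$ is $o(G)$. All statements are meant for $n$
larger than a threshold which, like the constants $c,C>0$, depends only
on $\nu,\rho,p_0,p_1$. A quantity is \emph{negligible} if it is
$O(n^{-k})$ for every $k$, uniformly in the other variables on which it
depends.

It is convenient to have finitely many particles. We thus replace
$\eta$ by the stationary exclusion process on the torus $\Z/2n^2\Z$,
regarded as a periodic configuration on $\Z$. The walk and the
variables $U$ still live on $\Z$, and Lemma~\ref{l:fkg} remains valid.
The law of $(X_t)_{t\le n}$ changes by a negligible amount in total
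variation. Indeed, use the same clocks and initial data in
$(-n^2,n^2)$. The arrows in $[0,n]\times[-n,n]$ then agree, unless a
stirring trajectory traced back from one of these points travels a
distance $n^2/2$.

For $1\le T\le n$, let $H_T$ be the event that during $[0,T]$ every
stirring trajectory on the torus has a range of diameter less than
$\lambda^2\sqrt T$. By Doob's inequality for the exponential of the
trajectory divided by $\sqrt T$, we have
$\PP(H_T^c)\le Cn^2e^{-\lambda^2/2}$, which is negligible.

We need one decorrelation estimate in time and one in space. The first
is designed to be effective also for rare events, and it is proven in
Appendix~\ref{sec:appa}.

\begin{lemma}
  \label{l:mix}
  Let $T\ge1$ and let $A$ be an event, of probability $q$, that depends
  on the arrows in $[0,T]\times[x-w,x+w]$, where $x\in\Z$ and
  $w=\lambda^5\sqrt T$. Let $A'$ be its translate in time by an integer
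  $u\in[2T,n]$. Then, up to a negligible additive error,
  \begin{equation*}
    \PP(A\cap A')\le(1+\lambda^2\theta)\,q^2+\theta^2q,
    \qquad \theta:=\lambda^6\sqrt{T/u}.
  \end{equation*}
\end{lemma}

\begin{lemma}
  \label{l:bar}
  Let $1\le T\le n$ and $r\ge\lambda^2\sqrt T$. If
  $\PP(X_T^*\le r)\ge1/2$, then $\PP(X_T^*>\lambda^3r)$ is negligible.
\end{lemma}

\begin{proof}
  We may assume $r\le n$. Pick an even $d\in[6r,7r]$. For
  $1\le|j|\le\lambda^2$, let $C_j$ be the event that
  $|\Phi_{0,t}(jd)-jd|\le r$ for all $t\le T$. Let $C_j'$ be the same
  event for the process in which only the bonds contained in
  $[jd-2r,jd+2r]$ are stirred. The events $C'_j$ are independent, and
  $C_j$ coincides with $C'_j$ on $H_T$. In particular
  $\PP(C_j')\ge1/3$. Up to a negligible probability, $C_j$ then occurs
  for some $j>0$ and for some $j<0$. The walk stays between the two
  corresponding paths, whence $X_T^*\le7\lambda^2r+r\le\lambda^3r$.
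\end{proof}

\section{Tail estimates}
\label{sec:tail}

For real $T\in[2,n]$ we measure the typical displacement up to time $T$
by
\begin{equation*}
  \ell(T):=\min\Big\{L\in2\Z_+:\ \PP(|X_t|>L)\le\frac1{10}
  \ \text{ for all even } t\le T\Big\}.
\end{equation*}
The function $\ell$ is nondecreasing and right continuous. If $\bar p$
is the probability that an arrow is $+1$, Lemma~\ref{l:fkg} gives
$\PP(|X_2|=2)\ge\bar p^2+(1-\bar p)^2\ge1/2$, so that $\ell\ge2$. By
minimality,
\begin{equation}
  \label{eq:min}
  \PP\big(|X_t|\ge\ell(T)\big)>\frac1{10}
  \qquad\text{for some even } t\le T.
\end{equation}
In this section we bound the tails of $X_t$ in terms of the value of
$\ell$ at later times. We first consider paths that stay in a window of
roughly diffusive size, and then remove this restriction.

\subsection{Repeated attempts}

A displacement that takes time $T$ can be attempted about $S/T$ times
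before time $S$. By Lemma~\ref{l:fkg}, a successful attempt does not
make a compensation more likely, either before or after it. This leads
to the following bound.

\begin{lemma}
  \label{l:slip}
  Let $2\le T\le S\le n$ and let $t\le T$ be even. Then
  \begin{equation*}
    \PP\big(|X_t|>3\ell(S),\ X_t^*\le\lambda^5\sqrt T\big)
    \le\Lambda\,\frac TS.
  \end{equation*}
\end{lemma}

\begin{proof}
  Set $L:=\ell(S)$ and $w:=\lambda^5\sqrt T$. Let $A$ be the event that
  $X_t>3L$ holds after all the arrows at sites outside $[-w,w]$ have
  been set to $-1$. It is increasing, it depends only on the arrows in
  $[0,t)\times[-w,w]$, and
  \begin{equation*}
    \{X_t>3L,\ X_t^*\le w\}\subset A\subset\{X_t>3L\}.
  \end{equation*}
  By symmetry, it suffices to prove $q:=\PP(A)\le\Lambda T/(2S)$. Pick
  an even $\Delta\in[\lambda^{20}T,2\lambda^{20}T]$ and set
  $N:=\lfloor S/\Delta\rfloor$. We shall show that $Nq<1$. This gives
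  $q\le2\Delta/S$, also when $N=0$, and hence the statement.

  Suppose $Nq\ge1$. For $0\le k<N$, let $A_k$ be the translate of $A$
  by $k\Delta$ in time and by $-L$ in space. On $A_k$ we have
  $\Phi_{k\Delta,k\Delta+t}(-L)\ge2L+2$. Set
  \begin{equation*}
    B_k:=\{X_{k\Delta}\ge-L\}\cap A_k\cap
    \{\Phi_{k\Delta+t,N\Delta}(2L+2)>L\}.
  \end{equation*}
  The three events on the right are increasing and depend on
  consecutive time intervals. By definition of $L$, the first and the
  third have probability at least $9/10$. Applying Lemma~\ref{l:fkg}
  twice, $\PP(B_k)\ge4q/5$.

  Since paths are ordered, $B_k\subset\{X_{N\Delta}>L\}$. The
  Cauchy-Schwarz inequality for $\sum_k\ind_{B_k}$ thus yields
  \begin{equation}
    \label{eq:sm}
    \frac1{10}\ge\PP\Big(\bigcup_kB_k\Big)
    \ge\frac{(4Nq/5)^2}{\sum_{j,k}\PP(A_j\cap A_k)}.
  \end{equation}
  For $j\ne k$ we use Lemma~\ref{l:mix}, in which
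  $\theta\le\lambda^{-4}|j-k|^{-1/2}$. Up to a negligible error, the
  denominator in \eqref{eq:sm} is at most
  \begin{equation*}
    Nq+(1+\lambda^{-2})N^2q^2+2\lambda^{-8}(1+\log N)Nq .
  \end{equation*}
  As $Nq\ge1$ and $N\le n$, it is smaller than $4N^2q^2$. The right
  hand side of \eqref{eq:sm} is then at least $4/25$, a contradiction.
\end{proof}

\subsection{Confinement at slow scales}

We say that a scale $T\ge2$ is \emph{slow} if
\begin{equation*}
  K^2T\le n\qquad\text{and}\qquad \ell(K^2T)\le\sqrt T/G.
\end{equation*}
This condition concerns only the position at fixed times. The next
lemma shows that it also excludes large excursions at random times.

\begin{lemma}
  \label{l:conf}
  If $T$ is slow, then $\PP(X_T^*>\lambda^5\sqrt T)$ is negligible.
\end{lemma}

\begin{proof}
  For $k\ge0$ set $T_k:=K^{-k}T$ and $r_k:=\lambda^{2-4k}\sqrt T$, so
  that $r_k\ge\lambda^2\sqrt{T_k}$. Let $k$ be the first index such
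  that $\PP(X^*_{T_k}\le r_k)\ge1/2$. It exists because $X^*_{T_k}=0$
  when $T_k<1$. If $k=0$ the statement follows from Lemma~\ref{l:bar}.
  We assume $k\ge1$ and derive a contradiction.

  Since $T_{k-1}\ge1$, we have $k-1\le\sqrt\lambda$. As $T$ is slow,
  \begin{equation}
    \label{eq:r}
    r:=r_{k-1}\ge\lambda^2\sqrt T/G\ge\lambda^2\ell(K^2T).
  \end{equation}
  Let $h:=\max\{2,2\lfloor T_k/2\rfloor\}$. Up to a negligible
  probability, every path started in $[0,T]\times[-n,n]$ moves by at
  most $\lambda^3r_k+2\le r/2$ during its first $h$ steps. This is
  trivial if $T_k<2$, and otherwise follows from Lemma~\ref{l:bar} and
  a union bound.

  By the choice of $k$, with probability larger than $1/2$ the walk
  leaves $[-r,r]$ within time $T_{k-1}$. If the previous bound holds,
  at the last multiple of $h$ strictly before the exit the walk is at
  distance at least $r/2$ from the origin. There are at most $2K+1$
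  multiples of $h$ in $[0,T_{k-1}]$. For one of them, say $t$, we thus
  have
  \begin{equation*}
    \PP\big(|X_t|\ge r/2,\ X_t^*\le r\big)\ge\frac1{5K}.
  \end{equation*}
  On the other hand $r\le\lambda^2\sqrt T$, and $r/2>3\ell(K^2T)$ by
  \eqref{eq:r}. Lemma~\ref{l:slip} with $S=K^2T$ bounds the same
  probability by $\Lambda/K^2$, which is smaller than $1/(5K)$.
\end{proof}

We now collect what is needed in the sequel. The second statement
below is a first, very weak, lower bound on the growth of $\ell$.

\begin{pro}
  \label{p:tail}
  If $T$ is slow, then for each $S\in[T,n]$ and each even $t\le T$
  \begin{equation}
    \label{eq:tail}
    \PP\big(|X_t|>3\ell(S)\big)\le2\Lambda\,\frac TS.
  \end{equation}
  If $T\ge2$ and $8T$ is slow, then
  \begin{equation}
    \label{eq:dou}
    \ell(\lambda^{22}T)\ge2\ell(T).
  \end{equation}
\end{pro}

\begin{proof}
  The bound \eqref{eq:tail} follows from Lemmata~\ref{l:slip} and
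  \ref{l:conf}. To prove \eqref{eq:dou}, take $t$ as in \eqref{eq:min}.
  By symmetry we may assume $\PP(X_t\ge\ell(T))\ge1/20$. By
  concatenating eight such displacements and using Lemma~\ref{l:fkg},
  $\PP(X_{8t}\ge8\ell(T))\ge20^{-8}$. On the other hand,
  \eqref{eq:tail} at the scale $8T$ gives
  $\PP(X_{8t}>3\ell(\lambda^{22}T))\le16/\lambda$. Hence
  $8\ell(T)\le3\ell(\lambda^{22}T)$.
\end{proof}

\section{Diffusive lower bound}
\label{sec:low}

We regard $D(T):=\ell(T)^2/T$ as the diffusivity at scale $T$.
Theorem~\ref{t:main} will follow from the fact that, once $D$ is small,
it can decrease only very slowly.

\begin{pro}
  \label{p:step}
  Let $T\ge2$ satisfy $K^9T\le n$ and $D(T)\le G^{-44}$. Then there
  exists $S\in[KT,n]$ such that $D(S)\ge\lambda^{-24}D(T)$.
\end{pro}

The proof is by contradiction. In the next three subsections we fix $T$
as in the statement, set $L:=\ell(T)$, and assume
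\begin{equation}
  \label{eq:abs}
  L\le G^{-22}\sqrt T,\qquad\quad
  \ell(S)\le\lambda^{-12}L\sqrt{S/T}\quad\text{for all } S\in[KT,n].
\end{equation}

\subsection{Choice of the scales}

Since $L\ge2$, we have $T\ge4G^{44}$. Every $T'\in[G^{-18}T,2KT]$ is
slow, because
\begin{equation*}
  \ell(K^2T')\le\ell(2K^3T)\le L\sqrt{2K^3}\le G^{-10}\sqrt T
  \le\sqrt{T'}/G.
\end{equation*}
We shall alternate \emph{active} periods of length $t$ with
\emph{waiting} periods of length $s$. We take $t\le T$ as in
\eqref{eq:min}. By \eqref{eq:abs} and \eqref{eq:tail} with $S=K^6T$,
\begin{equation}
  \label{eq:act}
  \PP(|X_t|\ge L)>\frac1{10},\qquad\quad
  \PP(|X_t|>K^3L)\le2\Lambda K^{-6}.
\end{equation}

To choose $s$, set $j:=\lceil2\log_2K\rceil\le3\sqrt\lambda$, so that
$\lambda^{22j}\le G^{17}$. Applying \eqref{eq:dou} at the scales
$\lambda^{-22i}T$, $i=1,\dots,j$, we get $\ell(G^{-17}T)\le L/K^2$. In
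particular $L\ge2K^2$. We can thus pick even integers
\begin{equation*}
  s\in[G^{-18}T,\,2G^{-18}T],\qquad\quad b\in[L/K,\,2L/K].
\end{equation*}
By \eqref{eq:tail} at the scale $s$, with $S=G^{-17}T$,
\begin{equation}
  \label{eq:wait}
  \PP(|X_s|>b)\le4\Lambda/G.
\end{equation}
Finally, we set $u_k:=k(t+s)$ for $0\le k\le K$, so that $u_K\le2KT$,
and
\begin{equation*}
  \delta:=T^{-1/4}/G.
\end{equation*}
The walk does not detect an increase of the density by $\delta$.

\begin{lemma}
  \label{l:tv}
  The laws of $X_{u_K}$ at the densities $\rho$ and $\rho+\delta$ are
  at total variation distance $o(K^{-4})$.
\end{lemma}

\begin{proof}
  Let $w:=\lambda^5\sqrt{2KT}$. By Pinsker's inequality, the two
  initial configurations can be coupled so that they agree in
  $[-2w,2w]$ outside an event of probability
  $C\delta\sqrt w=o(K^{-4})$. Use the same stirring and the same
  variables $U$ for both. If $H_{2KT}$ also occurs, the arrows agree in
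  $[0,2KT]\times[-w,w]$. By Lemma~\ref{l:conf}, the walk at density
  $\rho$ leaves this box with negligible probability.
\end{proof}

\subsection{Dragging the environment}

We here construct three exclusion processes on the torus by the
\emph{basic coupling}. Each ordered pair $(x,y)$ of neighbors has a
Poisson clock of rate $\nu$. When it rings, in each of the processes a
particle at $x$ moves to $y$ if $y$ is empty. This coupling preserves
the order between configurations. All the processes define arrows
through the same variables $U$, and we indicate the environment by a
superscript on $\Phi$ and $X$.

The first two processes, $\eta$ and $\zeta$, start from independent
pairs $\eta_0(x)\le\zeta_0(x)$ of Bernoulli variables with means $\rho$
and $\rho+\delta$. The three possible values of
$(\eta(x),\zeta(x))$ are exchanged at rate $\nu$ across each bond.
Hence the joint product law is stationary.

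The third process, $\xi$, starts from $\xi_0=\eta_0$ and follows the
same clocks, but it is translated at the end of each active period. Set
$y_0:=0$ and, successively for $k=0,\dots,K-1$,
\begin{equation*}
  \begin{split}
    Z_k&:=\Phi^\xi_{u_k,u_k+t}(y_k)-y_k,\\
    Y_k&:=(-K^3L)\vee Z_k\wedge(K^3L),\\
    y_{k+1}&:=y_k+Y_k-2b.
  \end{split}
\end{equation*}
At time $u_k+t$ the configuration $\xi$ is translated by $y_{k+1}-y_k$.
Note that all these numbers are even, and that
$|y_{k+1}-y_k|\le2K^3L$. We write $\Sigma:=Y_0+\dots+Y_{K-1}$.

\begin{lemma}
  \label{l:cx}
  Each $Z_k$ has the law of $X_t$. If $\EE(Y_0)\ge0$, then
  $\EE(\Sigma_+)\ge\sqrt K\,L/100$.
\end{lemma}

\begin{proof}
  Observe $\xi$, the clocks, and the variables $U$ in the frame whose
  origin moves from $y_k$ to $y_{k+1}$ at time $u_k+t$. Each change of
  frame is determined by the past, while the future clocks and uniform
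  variables are independent of the past and have a translation
  invariant law. In the moving frame the clocks and the uniform
  variables therefore have their original law. Moreover, in this frame
  $\xi$ is never translated and just follows the clocks. We have thus
  obtained a copy of the original model at density $\rho$, in which
  $Z_k$ is the displacement during $[u_k,u_k+t]$ of the path started
  from the origin. This proves the first statement.

  We next compare $\Sigma$ with a sum of independent variables, by a
  classical argument for positively dependent sums, see \cite{DDR}. For
  integers $x,y,a$,
  \begin{equation*}
    (x+y-a)_+=\sum_{z\in\Z}\ind_{\{x\ge z\}}\ind_{\{y\ge a+1-z\}}.
  \end{equation*}
  By Lemma~\ref{l:fkg} in the moving frame, the expectation of
  $(Y_0+\dots+Y_k-a)_+$ does not increase if $Y_k$ is replaced by an
  independent copy. Doing so for $k=K-1,\dots,1$, and conditioning on
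  the copies already introduced, we get
  $\EE(\Sigma_+)\ge\EE(\Sigma'_+)$, where $\Sigma'$ is the sum of $K$
  independent copies of $Y_0$.

  Let $m:=\EE(Y_0)\ge0$. Then $\EE(\Sigma'_+)\ge\EE|\Sigma'|/2$ and
  $\EE|\Sigma'|\ge Km$. By symmetrization, Khintchine's inequality with
  constant $1/\sqrt3$, and the Cauchy-Schwarz inequality, we also have
  $\EE|\Sigma'|\ge\sqrt{K/12}\;\EE|Y_0-m|$. Hence
  $\EE|\Sigma'|\ge\sqrt K\,\EE|Y_0|/5$. Since $\EE|Y_0|\ge L/10$ by
  \eqref{eq:act}, the second statement follows.
\end{proof}

We now show that a waiting period is long enough for the extra
particles of $\zeta$ to hide a translation of $\xi$.

\begin{lemma}
  \label{l:dom}
  Up to a negligible probability, $\xi_u\le\zeta_u$ for all
  $u\in[u_k,u_k+t)$ and all $k=0,\dots,K-1$.
\end{lemma}

\begin{proof}
  For an arc $I$ of the torus, let $\xi(I)$ be the number of particles
  of $\xi$ in $I$, and set $\|\xi-\eta\|:=\max_I|\xi(I)-\eta(I)|$. We
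  proceed in two steps.

  \smallskip\noindent\emph{Step 1.}
  Up to a negligible probability, $\|\xi_u-\eta_u\|\le K^3\sqrt L$ for
  all $u\le u_K$.

  By Lemma~\ref{l:ann}(i), this distance can increase only when $\xi$
  is translated. By the proof of Lemma~\ref{l:cx}, at each of these
  times $\xi$ is a random translate of a Bernoulli configuration with
  density $\rho$. By Hoeffding's inequality and a union bound, up to a
  negligible probability it satisfies
  $|\xi(J)-\rho|J||\le\lambda\sqrt{K^3L}$ for all arcs $J$ with
  $|J|\le2K^3L$. A translation by $d$ changes $\xi(I)$ by
  $\xi(J)-\xi(J')$, where $J,J'$ are arcs of length $|d|$. The $K$
  translations thus contribute at most
  $2K\lambda\sqrt{K^3L}\le K^3\sqrt L$.

  \smallskip\noindent\emph{Step 2.}
  Let $r:=\lfloor\sqrt s/\lambda^2\rfloor$ and divide the torus into
  \emph{blocks}, namely arcs with length between $r$ and $2r$. Let
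  $M:=\lceil\lambda^2\rceil$, so that $Mr^2\le s$. Up to a negligible
  probability, $\zeta(I)\ge\xi(I)$ for every block $I$ at all the times
  $v_{k,j}:=u_k+t+jr^2$, where $0\le k<K$ and $0\le j\le M$.

  Indeed, at each of these times $\zeta(I)-\eta(I)$ is binomial. By
  \eqref{eq:abs}, its mean is at least
  \begin{equation*}
    \delta r\ge\frac{T^{1/4}}{2\lambda^2G^{10}}
    \ge\frac{G\sqrt L}{2\lambda^2}\ge2K^3\sqrt L.
  \end{equation*}
  It is smaller than $K^3\sqrt L$ with probability at most
  $e^{-\delta r/8}$, which is negligible. The claim follows from a
  union bound and Step~1.

  \smallskip\noindent\emph{Conclusion.}
  Fix $k$. Let $R_j$ be the number of sites where $\xi>\zeta$ at time
  $v_{k,j}$, after the translation if $j=0$. Let $E_j$ be the event
  that at this time $\zeta(I)\ge\xi(I)$ for every block. By
  Lemma~\ref{l:ann}(ii) and the Markov property,
  \begin{equation*}
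    \EE\big(R_M\ind_{E_0\cap\dots\cap E_{M-1}}\big)\le2n^2(1-c)^M,
  \end{equation*}
  which is negligible. In view of Step~2, so is $\PP(R_M>0)$. If
  $R_M=0$, the order $\xi\le\zeta$ persists until the next translation.
  Finally, before the first translation $\xi=\eta\le\zeta$.
\end{proof}

\subsection{Proof of the inductive step}

\begin{proof}[Proof of Proposition~\ref{p:step}]
  The variable $Y_0$ is a symmetric truncation of $X_t$, and
  \eqref{eq:abs} involves only $|X|$. By symmetry we may thus assume
  $\EE(Y_0)\ge0$. Consider the event on which the following three
  conditions hold:
  \begin{itemize}
  \item[(a)] the conclusion of Lemma~\ref{l:dom};
  \item[(b)] $Z_k=Y_k$ for all $k<K$;
  \item[(c)] $\Phi^\eta_{u_k+t,u_{k+1}}(x)\ge x-b$ for all $k<K$ and
    all multiples $x$ of $b$ with $|x|\le2K^4L$.
  \end{itemize}
  By \eqref{eq:act}, (b) fails with probability at most
  $2\Lambda K^{-5}$. By \eqref{eq:wait}, (c) fails with probability at
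  most $20K^6\Lambda/G$. The event has therefore probability
  $1-o(K^{-4})$.

  On this event $X^\zeta_{u_k}\ge y_k$ for all $k\le K$, as we check by
  induction. If $X^\zeta_{u_k}\ge y_k$, then (a) and (b) give
  $X^\zeta_{u_k+t}\ge y_k+Y_k$. Let $x$ be the largest multiple of $b$
  not exceeding $y_k+Y_k$, which satisfies $|x|\le2K^4L$. Since
  $\zeta\ge\eta$, (c) yields
  $X^\zeta_{u_{k+1}}\ge x-b\ge y_{k+1}$. In particular
  \begin{equation*}
    X^\zeta_{u_K}\ge\Sigma-2Kb\ge\Sigma-4L.
  \end{equation*}
  Let $\psi(x):=x_+\wedge K^4L$ and note that $\psi(\Sigma)=\Sigma_+$.
  Lemmata~\ref{l:tv} and \ref{l:cx} now imply, for the walk at density
  $\rho$,
  \begin{equation}
    \label{eq:lb}
    \EE\,\psi(X_{u_K})\ge\EE(\Sigma_+)-4L-o(L)\ge\frac{\sqrt K\,L}{200}.
  \end{equation}

  We next bound the same expectation from above. Given
  $x\in(0,K^4L]$, set $S:=T\lambda^{24}x^2/(9L^2)$, so that
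  $S\le K^9T\le n$. If $S\ge2KT$, then $3\ell(S)\le x$ by
  \eqref{eq:abs}, and \eqref{eq:tail} at the scale $2KT$ gives
  \begin{equation*}
    \PP(X_{u_K}>x)\le\frac{4\Lambda KT}{S}
    =\frac{36KL^2}{\lambda^3x^2}.
  \end{equation*}
  If $S<2KT$ the same bound is trivial. Therefore
  \begin{equation*}
    \EE\,\psi(X_{u_K})\le\int_0^\infty\!dx\,
    \Big(1\wedge\frac{36KL^2}{\lambda^3x^2}\Big)
    =12\,\lambda^{-3/2}\sqrt K\,L,
  \end{equation*}
  which contradicts \eqref{eq:lb}.
\end{proof}

\subsection{Iteration over the scales}

\begin{proof}[Proof of Theorem~\ref{t:main}]
  We first bound $\ell(n)$, and then deduce the two statements.

  \smallskip\noindent\emph{Step 1.}
  For the model on $\Z$ and $n$ large, there is an even $t\le n$ such
  that
  \begin{equation}
    \label{eq:one}
    \PP\big(|X_t|\ge\sqrt n\,G^{-26}\big)\ge\frac1{11}.
  \end{equation}

  By \eqref{eq:min}, it suffices to show that
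  $\ell(n)\ge\sqrt n\,G^{-26}$ on the torus. Since $D(2)=2$, we can
  define $T_0:=\sup\{T\in[2,n]:D(T)>G^{-44}\}$. As $\ell$ is
  nondecreasing, $D(T_0)\ge G^{-44}$, and we are done if $T_0=n$.
  Otherwise, by right continuity, $D\le G^{-44}$ on $[T_0,n]$. As long
  as $K^9T_j\le n$, Proposition~\ref{p:step} provides
  $T_{j+1}\in[KT_j,n]$ with $D(T_{j+1})\ge\lambda^{-24}D(T_j)$. The
  procedure stops at some $m\le\sqrt\lambda$ with $T_m>n/K^9$. Since
  $\lambda^{24\sqrt\lambda}=G^6$,
  \begin{equation*}
    \ell(n)^2\ge T_mD(T_m)\ge nK^{-9}G^{-50}\ge nG^{-52}.
  \end{equation*}

  \smallskip\noindent\emph{Step 2.} Proof of (ii).

  In this case $X$ and $-X$ have the same law. Let $L$ be the smallest
  even integer not less than $a_n$, and let $t$ be as in
  \eqref{eq:one}. By Lemma~\ref{l:fkg},
  \begin{equation*}
    \PP(X_n\ge L)\ge\PP(X_t\ge L)\,\PP(\Phi_{t,n}(L)\ge L)
    \ge\frac1{22}\cdot\frac12 .
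  \end{equation*}
  The same bound holds for $-X_n$, and (ii) follows.

  \smallskip\noindent\emph{Step 3.} Proof of (i).

  Let $T:=\lfloor n/G\rfloor$ and let $L$ be the largest even integer
  such that $2L\le\sqrt T\,G^{-26}$. Then $L\ge2a_n$. We apply Step~1
  with the horizon $T$, noting that $G$ increases with the horizon, and
  then return to the torus of size $2n^2$. By symmetry we may assume
  $\PP(X_t\ge2L)\ge1/24$ for some $t\le T$.

  Let $A$ be the event that a path, started from $-L$ at some even
  time, reaches $L$ within time $T$ without leaving $[-L,L]$. By
  considering the last visit of $X$ to $0$ before it first hits $2L$,
  we see that $\PP(A)\ge1/24$. Let $A_k$ be the translate of $A$ in
  time by $2kT$, where $0\le k<N:=\lfloor n/(2T)\rfloor$, and note that
  $N\ge G/3$. Since paths are ordered, each $A_k$ implies $X_n^*\ge L$.
  By Lemma~\ref{l:mix}, for $j\ne k$ the covariance of $\ind_{A_j}$ and
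  $\ind_{A_k}$ is at most $2\lambda^{12}|j-k|^{-1/2}$. Chebyshev's
  inequality for $\sum_k\ind_{A_k}$ then gives
  \begin{equation*}
    \PP(X_n^*<2a_n)\le C\lambda^{12}N^{-1/2}.
  \end{equation*}
  Hence, for the model on $\Z$, $\PP(X_n^*<2a_n)\le G^{-1/3}$. This
  bound is summable along $n=2^j$. As $a_n\le2a_{2^j}$ for
  $2^j\le n\le2^{j+1}$, the Borel-Cantelli lemma concludes the proof.
\end{proof}

\appendix

\section{Time correlations}
\label{sec:appa}

We use the self-duality of the exclusion process together with the
following correlation inequality
\cite[Chapter~VIII, Proposition~1.7]{Li}. If $W,W'$ are the stirring
trajectories started from two distinct sites, then for each set of
sites $V$ and each $v\ge0$
\begin{equation}
  \label{eq:lig}
  \PP(W_v\in V,\ W'_v\in V)\le\PP(W_v\in V)\,\PP(W'_v\in V).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:mix}]
  Set
  \begin{equation*}
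    f(\eta_0):=\PP(A\cap H_T|\eta_0),\qquad
    g(\eta_T):=\PP(A\cap H_T|\eta_T).
  \end{equation*}
  The stirring during $[0,T]$ is independent of $\eta_0$. Since the
  Bernoulli measure is invariant under permutations, it is also
  independent of $\eta_T$. Hence $f$ and $g$ depend only on the sites
  in $V:=[x-2w,x+2w]$. They take values in $[0,1]$ and have mean at
  most $q$. By the Markov property, up to a negligible error
  $\PP(A\cap A')$ equals $\langle g,P_vf\rangle$. Here $v:=u-T\ge u/2$,
  $P_v$ is the semigroup of the exclusion process, and the scalar
  product is that of $L^2$ of the Bernoulli measure.

  Consider the orthonormal basis
  \begin{equation*}
    \chi_B(\eta):=\prod_{y\in B}
    \frac{\eta(y)-\rho}{\sqrt{\rho(1-\rho)}},
  \end{equation*}
  and let $f_k,g_k$ be the components of $f,g$ with $|B|=k$. They
  involve only sets $B\subset V$. The matrix element
  $\langle\chi_{B'},P_v\chi_B\rangle$ is the probability that stirring
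  carries $B$ to $B'$ in time $v$. It is symmetric, and it vanishes
  unless $|B|=|B'|$. A single trajectory is in $V$ at time $v$ with
  probability at most $Cw/\sqrt u\le\theta$. By \eqref{eq:lig}, the
  restriction of this matrix to the subsets of $V$ of size $k$ has row
  sums at most $\theta$ if $k=1$, and at most $\theta^2$ if $k\ge2$.
  The same bounds hold for its operator norm, so that
  \begin{equation*}
    \langle g,P_vf\rangle\le q^2+\theta\,\|f_1\|_2\|g_1\|_2
    +\theta^2\|f\|_2\|g\|_2 .
  \end{equation*}
  The last term is at most $\theta^2q$.

  For the middle term we use a crude form of the level one inequality
  of \cite{Ta}. If $f_1\ne0$, the function $h:=f_1/\|f_1\|_2$ is a
  linear form of norm one. By Hoeffding's inequality it exceeds $z>0$
  with probability at most $e^{-cz^2}$. Thus
  \begin{equation*}
    \|f_1\|_2=\langle f,h\rangle\le\lambda q
    +\langle h,\ind_{\{h>\lambda\}}\rangle,
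  \end{equation*}
  in which the last term is negligible. The same applies to $g_1$, and
  the lemma follows.
\end{proof}

\section{Annihilation of discrepancies}
\label{sec:appb}

We record two properties of the basic coupling. The first is the well
known ordering of height functions. The second is proven by a matching
argument similar to those in \cite{BT,CKR}.

\begin{lemma}
  \label{l:ann}
  Let $\xi,\zeta$ be exclusion processes on the torus, with
  deterministic initial data, evolving by the basic coupling.
  \begin{itemize}
  \item[(i)] The quantity $\max_I|\xi_u(I)-\zeta_u(I)|$, where $I$ runs
    over the arcs, is nonincreasing in $u$.
  \item[(ii)] Let $r\ge1$. Suppose that the torus is divided into arcs
    $I$ of length at most $2r$, each satisfying
    $\zeta_0(I)\ge\xi_0(I)$. Let $R(u)$ be the number of sites where
    $\xi_u>\zeta_u$. Then $\EE\,R(r^2)\le(1-c)R(0)$, where $c>0$
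    depends only on $\nu$.
  \end{itemize}
\end{lemma}

\begin{proof}
  Call a site a positive or a negative \emph{discrepancy} if
  $\zeta-\xi$ equals there $+1$ or $-1$. By inspection of the coupling,
  a discrepancy jumps at rate $\nu$ to each neighboring site at which
  the two processes agree. Two adjacent discrepancies of opposite sign
  annihilate as soon as one of the two clocks of their bond rings. No
  discrepancy is created and no two of them cross. The cyclic sequence
  of the signs thus changes only by the deletion of adjacent opposite
  pairs. Such a deletion cannot increase the largest absolute value of
  a sum of consecutive signs, which proves (i).

  To prove (ii), label the discrepancies and let adjacent ones of the
  same sign exchange their labels at rate $\nu$. By assumption, each
  negative discrepancy can be matched at time $0$ with a distinct
  positive one at distance at most $2r$. Until one of them is
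  annihilated, the members of a pair move as two independent random
  walks jumping at rate $\nu$ in each direction, and an attempt to jump
  on a discrepancy of the opposite sign results in annihilation. Two
  such walks meet within time $r^2$ with probability at least some
  $c'=c'(\nu)>0$. Each pair thus loses a member within time $r^2$ with
  probability at least $c'$. An annihilation decreases $R$ by one and
  affects at most two pairs, whence (ii) holds with $c=c'/2$.
\end{proof}

\end{document}
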